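# Delocalization of the integer-valued Gaussian free field on graphs of quadratic growth, and its failure on recurrent graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A theorem of Fröhlich and Spencer states that, at high temperature, the integer-valued Gaussian free field on $\mathbb Z^2$ fluctuates almost as much as the real-valued one. On a transient graph the field is localized at every temperature, and it is natural to ask whether transience is the only obstruction to delocalization.

We show that it is not, and we determine the volume growth that forces a delocalized phase. The Fröhlich–Spencer bound holds on *every* infinite connected graph whose balls have size $O(r^2)$, with no planarity, periodicity or doubling assumption. On the other hand, for every nondecreasing unbounded function $\omega$ there is a recurrent subgraph of $\mathbb Z^3$, with balls of size $O(r^2\omega(r))$, on which the field is localized at *all* temperatures. Both proofs reduce to estimating a Gaussian vector from its fractional parts.

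## 1 Introduction

In 1981, Fröhlich and Spencer [FS81] proved the following result (see [KP17] for an exposition and [Wir19] for zero boundary conditions):

**Fröhlich–Spencer Theorem.** *For every $\delta>0$ there is $\beta_0>0$ such that, for all $\beta\le\beta_0$, all squares $\Lambda\subset\mathbb Z^2$ and all $g\in\mathbb R^\Lambda$,*
$$\mathbb E\langle h,g\rangle^2\ \ge\ \frac{1-\delta}{\beta}\,\langle g,\Delta^{-1}g\rangle .$$

The notation makes sense on any infinite, connected, locally finite graph $\Gamma=(V,E)$. For a finite $\Lambda\subset V$, we extend functions on $\Lambda$ by zero and let
$$\mathcal E(f)=\sum_{\{x,y\}\in E}(f(x)-f(y))^2=\langle f,\Delta f\rangle ,$$
so that $\Delta$ is the Dirichlet Laplacian of $\Lambda$. The *integer-valued Gaussian free field* is the random $h\in\mathbb Z^\Lambda$ with probabilities proportional to $\exp(-\beta\mathcal E(h)/2)$. It is *localized* if $\sup_\Lambda\mathbb E\,h(x)^2<\infty$ for every $x$, and *delocalized* otherwise.

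Aizenman, Harel, Peled and Shapiro [AHPS21] showed that every graph has a critical value $\beta_c(\Gamma)\in[0,\infty]$, with delocalization below it and localization above it. The basic question is which graphs have $\beta_c>0$. Gaussian domination [FP78] shows that recurrence is necessary.

In this work, we show that recurrence is not sufficient, and we give the optimal sufficient condition in terms of uniform volume growth. We write $d$ for the graph distance and $B(x,r)$ for the closed ball.

**Theorem 1.** *There is an absolute constant $c_*>0$ with the following property. Let $\Gamma$ have maximum degree $D$ and satisfy*
$$|B(x,r)|\le Ar^2\qquad\text{for all }x\in V,\ r\ge1. \tag{1}$$
*Let $0<\beta\le c_*/(DA)$ and $\delta=e^{-1/(D\beta)}$. Then, for every finite $\Lambda\subset V$ and $g\in\mathbb R^\Lambda$,*
$$\frac{1-\delta}{\beta}\langle g,\Delta^{-1}g\rangle\ \le\ \mathbb E\langle h,g\rangle^2\ \le\ 2\ln\mathbb E\,e^{\langle h,g\rangle}\ \le\ \frac1\beta\langle g,\Delta^{-1}g\rangle . \tag{2}$$
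*In particular, if $R\ge2$ and $B(x,R)\subseteq\Lambda$, then $\mathbb E\,h(x)^2\ge\frac{1-\delta}{13DA\beta}\ln R$.*

**Theorem 2.** *Let $\omega:[1,\infty)\to[1,\infty)$ be nondecreasing and unbounded. There is a connected recurrent subgraph $\Gamma$ of $\mathbb Z^3$ such that $|B(x,r)|\le20r^2\omega(r)$ for all $x$ and $r\ge1$, and $\beta_c(\Gamma)=0$.*

Together these give a characterization:

**Corollary 3.** *Let $\omega:[1,\infty)\to[1,\infty)$ be nondecreasing. Then $\beta_c>0$ holds for all graphs with $\sup_x|B(x,r)|=O(r^2\omega(r))$ if and only if $\omega$ is bounded.*

The dependence on $A$ in Theorem 1 is also optimal. The slab $\mathbb Z^2\times\{1,\dots,m\}$ has $D\le6$ and satisfies (1) with $A=5m$, while Theorem 14 below gives $\beta_c\le C/m$.

### 1.1 Earlier work

**Delocalization.** The proof in [FS81] is a multiscale expansion of the dual Coulomb gas. Lammers [Lam20] found a percolation argument for doubly periodic planar graphs of degree three. It was extended to all doubly periodic planar graphs in [AHPS21], using the lattice inequalities of Regev and Stephens-Davidowitz [RS17]. Van Engelenburg and Lis [EL23] treated periodic "almost planar" graphs. Dario, van Engelenburg and Garban [DEG26] treated two-dimensional shift-invariant graphs and percolation disorder, and Garban [Gar23] adapted the Fröhlich–Spencer method to certain inhomogeneous conductances.

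These results rely on an underlying planar or lattice structure. Condition (1) provides neither. For example, it allows the graph to contain subdivisions of arbitrarily large expanders.

**Localization on recurrent graphs.** For random homomorphisms and Lipschitz functions on trees, Heller and Spinka [HS26] characterize delocalization by recurrence. They point out that this fails on general graphs, since homomorphisms and $1$-Lipschitz functions are localized on $\mathbb Z^2\times\{0,1\}^k$ for large $k$; see [Pel17]. There the model is fixed first and the graph is then made thick enough. Each of those graphs has $\beta_c>0$, whereas Theorem 2 gives one graph for all temperatures.

**Estimation.** Garban and Sepúlveda [GS20] studied the reconstruction of the real-valued free field on $\mathbb Z^2$ from its fractional parts. They observed that the posterior is a shifted integer-valued field, and we use their annealed Peierls argument in Section 4. Garban and Spencer [GS22] obtained long-range order for the XY model in dimension at least three through a comparison with a Bayesian problem. Our reduction is in the same spirit.

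### 1.2 Proof strategy for Theorem 1

By Poisson summation, it is enough to bound the covariance of the dual Coulomb gas from above. An inequality from [RS17] bounds this covariance by the error of *any* estimator in the following problem. Put a small white noise on the edges, observe its divergence modulo $1$, and estimate the divergence.

Rounding each coordinate is correct except at rare vertices. However, each mistake is an isolated integer charge, and the total effect of such charges on a slowly varying test function is too large. We therefore correct the estimate scale by scale. Under (1), a logarithmic cutoff function has small energy, so it measures the net error in a region very reliably. We cancel that error by placing an opposite charge nearby. What remains is a sparse family of neutral clusters, which only interact with the gradient of the test function.

Grouping charges into neutral clusters on rapidly growing scales goes back to [FS81], and logarithmic cutoffs appear in [MS77]. Our estimator follows the pattern of hierarchical error correction [Gác86, BH13]. Since the noise is independent, no expansion of a partition function is needed.

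### 1.3 Open directions

We leave several questions for future work:

- Can (1) be replaced by a condition on resistances? The energy–entropy heuristic suggests requiring that every ball of radius $r$ in the effective resistance metric have at most $e^{O(r)}$ vertices.
- We only treat the quadratic potential. We do not know whether Theorem 1 has an analogue for all convex potentials.
- Does the low-temperature XY model have power-law lower bounds on correlations under a comparable geometric assumption? Without planarity this does not follow by duality.

### 1.4 Outline of the paper

- Section 2 reduces variance bounds for discrete Gaussians to estimation problems.
- Section 3 constructs the multiscale estimator and proves Theorem 1.
- Section 4 proves localization on slabs and deduces Theorem 2.
- The appendix proves the inequality that we use from [RS17].

## 2 Discrete Gaussians and estimation modulo one

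Let $Q$ be a positive definite quadratic form on $\mathbb R^N$. For $y\in\mathbb R^N$, let $X_y$ be the random point of $\mathbb Z^N+y$ with probabilities proportional to $e^{-Q/2}$.

**Theorem 4** ([RS17]). *For all $y,f\in\mathbb R^N$ we have $\operatorname{Var}\langle X_y,f\rangle\ge\mathbb E\langle X_0,f\rangle^2$.*

For completeness, a proof is given in Appendix A. We write $\operatorname{mmse}(U\mid Y)=\mathbb E\operatorname{Var}(U\mid Y)$. This is the least mean squared error of an estimator of $U$ based on $Y$.

**Lemma 5.** *Let $W$ have density proportional to $e^{-Q/2}$ on $\mathbb R^N$. Then*
$$\mathbb E\langle X_0,f\rangle^2\ \le\ \operatorname{mmse}\big(\langle W,f\rangle\mid W\bmod1\big)\ \le\ \mathbb E\langle W,f\rangle^2 .$$

*Proof.* Conditioned on $W\equiv y\bmod1$, the vector $W$ is distributed as $X_y$. Apply Theorem 4 and average over $y$. $\square$

We also need the standard duality with the Coulomb gas. Let $s=\beta/(4\pi^2)$, and let $q\in\mathbb Z^\Lambda$ have probabilities proportional to $\exp(-\langle q,\Delta^{-1}q\rangle/(2s))$.

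**Lemma 6.** *For every $f\in\mathbb R^\Lambda$,*
$$\mathbb E\,e^{\langle h,\Delta f\rangle}=e^{\mathcal E(f)/(2\beta)}\;\mathbb E\cos\frac{2\pi\langle q,f\rangle}{\beta},\qquad
\mathbb E\langle h,\Delta f\rangle^2=\frac1\beta\Big(\mathcal E(f)-\frac{\mathbb E\langle q,f\rangle^2}{s}\Big).$$

*Proof.* We have $-\frac\beta2\mathcal E(h)+\langle h,\Delta f\rangle=\frac1{2\beta}\mathcal E(f)-\frac\beta2\mathcal E(h-f/\beta)$. Poisson summation over $h$ gives the first identity. For the second, replace $f$ by $tf$ and differentiate twice at $t=0$. $\square$

## 3 Delocalization on graphs of quadratic growth

Throughout this section the assumptions of Theorem 1 hold and $\Lambda$ is fixed. All fields vanish outside $\Lambda$.

Orient the edges arbitrarily and let $(\xi_e)_{e\in E}$ be independent $N(0,s)$ variables. For $x\in\Lambda$, let $w(x)$ be the sum of $\xi_e$ over the edges entering $x$ minus the sum over the edges leaving $x$. Then $\langle w,f\rangle$ has variance $s\mathcal E(f)$. Hence the density of $w$ is proportional to $\exp(-\langle w,\Delta^{-1}w\rangle/(2s))$. Our main technical result is the following.

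**Theorem 7.** *For every $f\in\mathbb R^\Lambda$ we have $\operatorname{mmse}(\langle w,f\rangle\mid w\bmod1)\le\delta s\,\mathcal E(f)$.*

We start with the cutoff functions. Let $\operatorname{Lip}(f)$ denote the largest increment of $f$ along an edge.

**Lemma 8.** *Let $x\in V$, $a\ge1$ and $b\ge2a$. There is $\psi:V\to[0,1]$, equal to $1$ on $B(x,a)$ and to $0$ outside $B(x,b)$, with*
$$\mathcal E(\psi)\le\frac{13DA}{\ln(b/a)},\qquad \operatorname{Lip}(\psi)\le\frac1{a\ln(b/a)} .$$

*Proof.* Let $\psi(y)$ be $\ln(b/d(x,y))/\ln(b/a)$, truncated to $[0,1]$. Along an edge from distance $u$ to distance $u+1$, the increment is at most $1/(\max(u,a)\ln(b/a))$, and it vanishes if $u\ge b$.

By (1), the edges with $u<a$ contribute at most $DA/\ln^2(b/a)$ to the energy. Each range $2^ia\le u<2^{i+1}a$ contributes at most four times as much. At most $1+\log_2(b/a)$ ranges contribute, and $5+4\log_2(b/a)\le13\ln(b/a)$. $\square$

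*Theorem 7 implies Theorem 1.* Lemma 5 gives $\mathbb E\langle q,f\rangle^2\le\delta s\mathcal E(f)$. The first and third inequalities in (2) then follow from Lemma 6 with $f=\Delta^{-1}g$.

The function $t\mapsto\ln\mathbb E\,e^{t\langle h,g\rangle}$ and its derivative vanish at $0$. Its second derivative is $\operatorname{Var}\langle X_y,g\rangle$ for the form $Q=\beta\mathcal E$ and $y=-t\Delta^{-1}g/\beta$. Thus Theorem 4 gives the middle inequality.

Finally, $\Delta^{-1}(x,x)=\sup_f f(x)^2/\mathcal E(f)$, and we apply Lemma 8 with $a=1$ and $b=R$. $\square$

**Plan for proving Theorem 7.** Section 3.1 defines the estimator and states the inductive estimate. Section 3.2 bounds the effect of the clusters left behind, and Section 3.3 bounds the total size of the charges in a ball. Section 3.4 closes the induction, and Section 3.5 concludes.

### 3.1 The estimator

Let
$$M=1000,\qquad \ell_0=\exp\frac1{9MDs},\qquad \ell_{j+1}=\ell_j^{3/2}.$$
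By taking $c_*$ small, we may assume that $\ell_0$ exceeds any given absolute constant and that $D\le A\le\ln\ell_0$. Note also that $2^j\le(\ln\ell_j)^2$. Thus absolute constants and fixed powers of $A$, $D$, $2^j$ and $\ln\ell_j$ are smaller than any fixed positive power of $\ell_j$. We will use this without comment.

Fix an enumeration of $V$. Let $[t]$ be the integer nearest to $t$, with ties broken towards zero. We define estimates $w_j$ of $w$, starting from $w_0=w-[w]$.

At step $j$, write $\ell=\ell_j$ and call $x$ *interior* if $B(x,\ell^{1.4})\subseteq\Lambda$. An interior vertex has two *tests*, given by Lemma 8. The test $\psi_x$ has radii $(\ell^{1.1},\ell^{1.2})$, and the test $\Psi_x$ has radii $(\ell^{1.3},\ell^{1.4})$. Each test $\psi$ is supported in $\Lambda$ and satisfies
$$\mathcal E(\psi)\le130DA/\ln\ell,\qquad\operatorname{Lip}(\psi)\le\ell^{-1.1}. \tag{3}$$
The step proceeds as follows.

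1. An interior vertex $x$ is *alarmed* if $|\langle w_j,\psi_x\rangle|\ge1/2$.
2. An alarmed vertex $x$ is a *leader* if it is the first alarmed vertex of $B(x,\ell^{1.3})$.
3. Let $c_j(x)=-[\langle w_j,\Psi_x\rangle]$ if $x$ is a leader and this integer has absolute value at most $\ell^{1/20}$. Otherwise let $c_j(x)=0$.
4. Let $w_{j+1}=w_j+c_j$.

Distinct leaders are at distance more than $\ell^{1.3}$. Almost surely, every $w_j$ is a function of $w\bmod1$.

To analyze the error, we define integer fields $b_j$ and $z_j$, starting from $b_0=[w]$. At step $j$, link two vertices of $\operatorname{supp}(b_j-c_j)$ if their distance is at most $\ell^{1.3}$, and call the connected components *clusters*. The *mass* of a cluster $K$ is $\sum_K|b_j-c_j|$, and $K$ is *neutral* if $\sum_K(b_j-c_j)=0$. We call $K$ *removable* if:

- its diameter is at most $\ell^{1.3}$ and its mass is at most $\ell$; and
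- it is neutral, or its distance to $V\setminus\Lambda$ is at most $2\ell^{1.4}$.

Let $z_j$ be the restriction of $b_j-c_j$ to the removable clusters, and let $b_{j+1}=b_j-c_j-z_j$. By induction,
$$w=w_j+b_j+\sum_{k<j}z_k. \tag{4}$$

We call a random variable *$(x,r)$-local* if it depends only on those $\xi_e$ for which $e$ has an endpoint in $B(x,r)$. Such variables are jointly independent when their centers are at pairwise distances more than $2r+1$.

**Claim 9.** *The fields $w_j,b_j,c_j,z_j$ are odd functions of $\xi$. The variables $w_j(x)$ and $b_j(x)$ are $(x,\ell_j)$-local, and they are $(x,0)$-local for $j=0$. At step $j$, the event that $x$ is alarmed is $(x,2\ell_j^{1.2})$-local. Whether $x$ lies in a removable cluster, together with that cluster and the values of $z_j$ on it, is $(x,\ell_{j+1})$-local.*

*Proof.* We use induction on $j$. Replacing $\xi$ by $-\xi$ preserves alarms, leaders, clusters and removability, which gives oddness. The alarm at $x$ depends on $w_j$ in $B(x,\ell^{1.2})$, and $c_j(x)$ depends on $w_j$ in $B(x,\ell^{1.4})$. The removable cluster of $x$, if there is one, is determined by $b_j-c_j$ in $B(x,2\ell^{1.3})$. Finally, $\ell+\ell^{1.4}+2\ell^{1.3}\le\ell^{1.5}$. $\square$

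A test $\psi$ at step $j$ is *accurate* if $|\langle w_j+b_j,\psi\rangle|<1/2$.

**Proposition 10.** *For every $j\ge0$:*

- $(\mathrm I_j)$ *For every $x$, we have $\Pr[b_j(x)\ne0]\le\ell_j^{-M}$.*
- $(\mathrm{II}_j)$ *Every test at step $j$ is accurate with probability at least $1-\ell_j^{-2M}$.*

If $x$ is alarmed, then either $\psi_x$ is inaccurate or $b_j$ is nonzero somewhere in $B(x,\ell_j^{1.2})$. Hence $(\mathrm I_j)$ and $(\mathrm{II}_j)$ imply
$$\Pr[x\text{ is alarmed at step }j]\le\ell_j^{3-M},\qquad\Pr[b_j(x)\ne c_j(x)]\le\ell_j^{4-M}. \tag{5}$$

### 3.2 The effect of removed clusters

Let $f\in\mathbb R^\Lambda$, and let $K$ be a removable cluster at step $k$ with first vertex $y$. If $K$ is neutral, let $o=y$. Otherwise let $o\notin\Lambda$ be within distance $2\ell_k^{1.4}$ of $K$, so that $f(o)=0$. In both cases,
$$\sum_{v\in K}z_k(v)f(v)=\sum_{v\in K}z_k(v)\big(f(v)-f(o)\big).$$
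Each $v\in K$ is joined to $o$ by a geodesic of length at most $3\ell_k^{1.4}\le\ell_{k+1}$, which stays in $B(y,\ell_{k+1})$. Let $\mathcal E_y(f)$ be the energy of $f$ on the edges inside this ball. Then
$$\Big|\sum_{v\in K}z_k(v)f(v)\Big|\le\operatorname{mass}(K)\cdot\min\Big(\ell_{k+1}\operatorname{Lip}(f),\ \sqrt{\ell_{k+1}\mathcal E_y(f)}\Big). \tag{6}$$

**Lemma 11.** *Assume $(\mathrm I_k)$ and $(\mathrm{II}_k)$. For every $f\in\mathbb R^\Lambda$,*
$$\mathbb E\langle z_k,f\rangle^2\le\ell_k^{-M/2}\mathcal E(f).$$
*If moreover $\operatorname{Lip}(f)\le\ell_k^{-7}$, then $\mathbb E\exp\langle z_k,f\rangle\le\exp\big(\ell_k^{-M/2}\mathcal E(f)\big)$.*

*Proof.* Write $\ell=\ell_k$ and $\langle z_k,f\rangle=\sum_{y\in\Lambda}U_y$. Here $U_y$ is the contribution of the removable cluster with first vertex $y$, or zero if there is none. By Claim 9, $U_y$ is odd in $\xi$, hence has mean zero, and it is $(y,\ell^{1.5})$-local.

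By (1), we can greedily color $\Lambda$ with $\chi\le\ell^4$ colors so that vertices of the same color are at distance more than $3\ell^{1.5}$. The variables $U_y$ of each color are then independent.

By (5) and (6), $\mathbb EU_y^2\le\ell^{4-M}\ell^{3.5}\mathcal E_y(f)$. By (1), $\sum_y\mathcal E_y(f)\le\ell^4\mathcal E(f)$. Therefore
$$\chi\sum_y\mathbb EU_y^2\le\ell^{16-M}\mathcal E(f)\le\ell^{-M/2}\mathcal E(f).$$
The first statement follows by Cauchy–Schwarz over the colors.

If $\operatorname{Lip}(f)\le\ell^{-7}$, then (6) gives $|\chi U_y|\le1$, so $\mathbb Ee^{\chi U_y}\le\exp(\chi^2\mathbb EU_y^2)$. Hölder's inequality over the colors gives $\mathbb E\exp\sum_yU_y\le\exp(\chi\sum_y\mathbb EU_y^2)$. $\square$

### 3.3 The charges in a ball have small mass

The tests at step $j$ are flat enough for the exponential bound in Lemma 11 only when $k$ is well below $j$. We handle the last twelve steps by counting. Let
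$$\gamma=(2/3)^{12},\qquad i=\max(0,j-12).$$
Then $\gamma<1/100$ and $\gamma(M-3)>6$. We have $\ell_k\ge\ell_j^\gamma$ for $k\ge i$, and $\ell_i=\ell_j^\gamma$ if $i\ge1$.

**Lemma 12.** *Assume $(\mathrm I_k)$ for $k\le j$ and $(\mathrm{II}_k)$ for $k<j$. For every $x$, with probability at least $1-\ell_j^{-3M}$,*
$$\sum_{y\in B(x,\ell_j^2)}\Big(|b_j(y)|+\sum_{i\le k<j}|z_k(y)|\Big)\le\ell_j^{1/20}.$$

*Proof.* Write $\ell=\ell_j$ and $B=B(x,\ell^2)$, so that $|B|\le\ell^5$. Pointwise, $|b_{k+1}|+|z_k|\le|b_k|+|c_k|$. It therefore suffices to bound the sum of $|b_i|+\sum_{i\le k<j}|c_k|$ over $B$.

*The corrections.* Fix $i\le k<j$. By Claim 9, alarms at pairwise distances more than $\ell_k^{1.3}$ are independent. By (5), each has probability at most $\ell^{-6}$. Hence $B$ contains $4M$ or more leaders of step $k$ with probability at most $(\ell^5\ell^{-6})^{4M}=\ell^{-4M}$. Each leader contributes at most $\ell_k^{1/20}\le\ell^{1/30}$.

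*The support of $b_i$.* The values of $b_i$ at pairwise distances more than $3\ell^\gamma$ are independent, both for $i=0$ and for $i\ge1$. Each is nonzero with probability at most $\ell^{-6}$. So, except with probability $\ell^{-4M}$, a maximal subset of $B\cap\operatorname{supp}b_i$ with such pairwise distances has fewer than $4M$ elements. In that case $|B\cap\operatorname{supp}b_i|\le36MA\ell^{2\gamma}$.

*The values of $b_i$.* Each $w(y)$ is Gaussian with variance at most $Ds\le1$. So, except with probability $\ell^{-4M}$, we have $|w|\le\ell^\gamma$ on $B$. Then, on $B$,
$$|b_i|\le|w|+\tfrac12+\sum_{k<i}\ell_k^{1/20}\le3\ell^\gamma .$$

Altogether, with probability at least $1-14\ell^{-4M}$, the sum is at most $48M\ell^{1/30}+108MA\ell^{3\gamma}\le\ell^{1/20}$. $\square$

### 3.4 Proof of Proposition 10

Statement $(\mathrm I_0)$ holds because $\Pr[|w(x)|\ge1/2]\le2e^{-1/(8Ds)}=2\ell_0^{-9M/8}$. Assume $(\mathrm I_k)$ for $k\le j$ and $(\mathrm{II}_k)$ for $k<j$, and write $\ell=\ell_j$.

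**Proof of $(\mathrm{II}_j)$.** Let $\psi$ be a test at $x$. By (4),
$$\langle w_j+b_j,\psi\rangle=\langle w,\psi\rangle-\sum_{i\le k<j}\langle z_k,\psi\rangle-\sum_{k<i}\langle z_k,\psi\rangle .$$
We show that, with high probability, each of the three terms has absolute value less than $1/6$.

By (3), the first term is Gaussian with variance at most $130DAs/\ln\ell$. Since $DAs\le c_*$, for small $c_*$ we get
$$\Pr\big[|\langle w,\psi\rangle|\ge1/6\big]\le2\exp\Big(-\frac{\ln\ell}{72\cdot130\,DAs}\Big)\le\ell^{-3M}.$$

In the second term, every removed cluster that meets $\operatorname{supp}\psi$ lies in $B(x,\ell^2)$. By (3), (6) and Lemma 12, except with probability $\ell^{-3M}$, this term has absolute value at most $\ell^{1/20}\cdot\ell\cdot\ell^{-1.1}<1/6$.

For the third term, fix $k<i$ and let $\lambda=48M\,2^k\ln\ell$. Since $\ell_k\le\ell^\gamma$, we have $\operatorname{Lip}(\lambda\psi)\le\ell^{-1}\le\ell_k^{-7}$. Also,
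$$\ell_k^{-M/2}\mathcal E(\lambda\psi)\le130DA(48M)^2\,4^k\ell_k^{-M/2}\ln\ell\le\ln\ell .$$
Lemma 11, applied to $\pm\lambda\psi$, and Markov's inequality give
$$\Pr\big[|\langle z_k,\psi\rangle|\ge2^{-k}/12\big]\le2\ell^{1-4M}.$$
These thresholds sum to less than $1/6$. The total failure probability is at most $2\ell^{-3M}+2j\ell^{1-4M}\le\ell^{-2M}$.

**Proof of $(\mathrm I_{j+1})$.** Fix $x$, and let $B=B(x,\ell^{1.5})$, $B'=B(x,\ell^{1.5}/2)$ and $K_0=B\cap\operatorname{supp}b_j$. Consider the event that:

- $K_0$ is empty or has diameter at most $3\ell$;
- $\sum_{K_0}|b_j|\le\ell^{1/20}$;
- both tests are accurate at every interior vertex of $B$.

We have $|B|\le\ell^4$, and values of $b_j$ at distance more than $3\ell$ are independent. By $(\mathrm I_j)$, Lemma 12 and $(\mathrm{II}_j)$, the event fails with probability at most
$$\ell^{8-2M}+\ell^{-3M}+2\ell^{4-2M}\le\ell^{-3M/2}=\ell_{j+1}^{-M}.$$
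It remains to show that $b_{j+1}(x)=0$ on this event. We may assume $b_j(x)\ne c_j(x)$, and we need to show that the cluster of $x$ is removable.

Tests at vertices of $B'$ are supported in $B$. By accuracy, every alarmed vertex of $B'$ is therefore within distance $\ell^{1.2}$ of $K_0$. Let $K_1$ be the union of $K_0$ and the alarmed vertices of $B'$. Its diameter is at most $3\ell+2\ell^{1.2}<\ell^{1.3}$, and it contains $x$. In particular $K_0\neq\emptyset$, and $B'$ contains at most one leader.

It follows that the cluster of $x$ is $K=B'\cap\operatorname{supp}(b_j-c_j)\subseteq K_1$. Its diameter is less than $\ell^{1.3}$ and its mass is at most $2\ell^{1/20}$. If $d(x,V\setminus\Lambda)\le2\ell^{1.4}$, then $K$ is removable. Otherwise all vertices of $K_1$ are interior. Let $\sigma=\sum_{K_0}b_j$, an integer with $|\sigma|\le\ell^{1/20}$. There are two cases.

- Some vertex of $B'$ is alarmed. The first such vertex $y$ is a leader, and $\Psi_y=1$ on $K_0$. Thus $\langle b_j,\Psi_y\rangle=\sigma$, and accuracy gives $c_j(y)=\sigma$.
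- No vertex of $B'$ is alarmed, so $c_j=0$ on $B'$. For $y\in K_0$ we have $\psi_y=1$ on $K_0$. Hence $|\sigma|\le|\langle w_j+b_j,\psi_y\rangle|+|\langle w_j,\psi_y\rangle|<1$, and $\sigma=0$.

In both cases $K$ is neutral, and hence removable. $\square$

### 3.5 Proof of Theorem 7

Since $\Lambda$ is finite and $\Gamma$ is infinite and connected, there are no interior vertices for large $j$. Hence $|b_j|\le|b_0|+C$ for a deterministic $C$ that does not depend on $j$. Together with $(\mathrm I_j)$, this gives $\langle b_j,f\rangle\to0$ in $L^2$. By (4) and Lemma 11,
$$\limsup_{j\to\infty}\big\|\langle w-w_j,f\rangle\big\|_2\le\sum_{k\ge0}\ell_k^{-M/4}\sqrt{\mathcal E(f)}\le2\ell_0^{-M/4}\sqrt{\mathcal E(f)} .$$
Let $u=1/(Ds)$, which is large and at least $D$. Since $w_j$ is a function of $w\bmod1$, we conclude that
$$\operatorname{mmse}\big(\langle w,f\rangle\mid w\bmod1\big)\le4e^{-u/18}\mathcal E(f)\le4u^2e^{-u/18}\,s\mathcal E(f)\le e^{-u/(4\pi^2)}s\mathcal E(f).$$
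The last expression equals $\delta s\mathcal E(f)$. $\square$

## 4 Localization on recurrent graphs

In this section we apply Lemma 5 to the height function itself, rather than to its dual.

**Definition 13.** A *cell* is a square $Lu+[0,L)^2$ in $\mathbb Z^2$, where $u\in\mathbb Z^2$. An *$(m,L)$-slab* is a graph on $\mathbb Z^2\times\{1,\dots,m\}$ in which each layer contains all edges of $\mathbb Z^2$, and $P\times\{1,\dots,m\}$ induces a connected subgraph for every cell $P$.

**Theorem 14.** *There is an absolute constant $C_*$ such that, if $\Gamma$ contains an $(m,L)$-slab as a subgraph, then the field on $\Gamma$ is localized for every $\beta\ge C_*/m$.*

The essential point is that the threshold does not depend on $L$, so the layers may be joined as sparsely as we like.

*Theorem 14 implies Theorem 2.* Choose powers of two $L_1<L_2<\cdots$ with $\min(\omega(L_i/2),\ln(L_i/2))\ge i$. Take the layers $\mathbb Z^2\times\{i\}$ for $i\ge1$. Join layer $i$ to layer $i+1$ by vertical edges at the points of
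$$J_i=(L_i/2,0)+L_i\mathbb Z^2 .$$
The first $m$ layers form an $(m,L_m)$-slab. Since $m$ is arbitrary, $\beta_c=0$.

We have $J_{i+1}\subseteq L_i\mathbb Z^2$. Thus a path from layer $i$ to layer $i+2$ takes at least $L_i/2$ steps. A ball of radius $r$ therefore meets at most $3+\#\{i:L_i\le2r\}$ layers, where the term $3$ accounts for the layer of the center and the two extreme layers. It has at most $5r^2$ vertices in each. So
$$|B(x,r)|\le5r^2\big(3+\min(\omega(r),\ln r)\big)\le20r^2\omega(r).$$

Finally, let $e_r$ be the number of edges between distances $r$ and $r+1$ from a fixed vertex. By Cauchy–Schwarz and the bound $|B(x,r)|\le5r^2(3+\ln r)$, we have $\sum_{2^k\le r<2^{k+1}}1/e_r\ge c/k$ for some $c>0$ and all $k\ge1$. The graph is recurrent by the Nash-Williams criterion [LP16, Section 2.5]. $\square$

### 4.1 Reduction to a network of trees

Fix integers $n,N\ge1$ and let $U=[-N,N]^2\cap\mathbb Z^2$. Attach to each $u\in U$ a complete binary tree of depth $n$ rooted at $u$, and attach one *pendant* vertex to each leaf. For a real function $t$ on this network, with $t_u=0$ for $u\in\mathbb Z^2\setminus U$, let
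$$Q'(t)=\kappa\sum_{\text{lattice and tree edges}}(\nabla t)^2+\kappa'\sum_{\text{pendant edges}}(\nabla t)^2,\qquad\kappa=\frac{\beta m}{1024},\quad\kappa'=\frac{\beta}{2mL^2}.$$

We map functions on $\Lambda$ to functions on the network by averaging. Let $S=2^{n+1}L$. Take $N$ so large that the part of $\Lambda$ in the slab lies over the blocks $Su+[0,S)^2$ with $u\in U$. Index the vertices of the tree at $u$ by pairs $(k,a)$ with $0\le k\le n$ and $0\le a<2^{n-k}$, where the parent of $(k,a)$ is $(k+1,\lfloor a/2\rfloor)$. To this vertex we associate the square
$$P_{u,k,a}=Su+2^kL\cdot\big([a,a+1)\times[1,2)\big).$$

For $f\in\mathbb R^\Lambda$, the value of $Tf$ at this vertex is the average of $f$ over $P_{u,k,a}\times\{1,\dots,m\}$. The squares of the leaves are distinct cells. At the pendant of a leaf, $Tf$ equals the value of $f$ at one fixed vertex over the corresponding cell.

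**Lemma 15.** *For every $f\in\mathbb R^\Lambda$ we have $Q'(Tf)\le\beta\mathcal E(f)$.*

*Proof.* Let $\bar f:\mathbb Z^2\to\mathbb R$ be the average of $f$ over the $m$ layers. By convexity, its energy on $\mathbb Z^2$ is at most $\mathcal E(f)/m$.

On a rectangle $R$ with sides at most $r$, the Poincaré inequality reads $\sum_R(\bar f-\operatorname{avg}_R\bar f)^2\le r^2\mathcal E_R(\bar f)$, where $\mathcal E_R$ is the energy inside $R$. Hence the averages of $\bar f$ over two squares in $R$ of side at least $r/4$ have squared difference at most $64\mathcal E_R(\bar f)$.

For a tree edge, take $R$ to be the smallest rectangle containing the squares of the child and the parent. Its sides are two and three times the side of the child. For a lattice edge, take $R$ to be the union of the two blocks. Every point lies in at most four rectangles of each kind, counted with multiplicity. So the first sum in $Q'(Tf)$ is at most $512\mathcal E(f)/m$.

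The subgraph over a cell is connected and has $mL^2$ vertices. The squared oscillation of $f$ on it is therefore at most $mL^2$ times its energy. So the second sum is at most $mL^2\mathcal E(f)$. $\square$

From now on, let $t$ be the Gaussian field with density proportional to $e^{-Q'/2}$, and let $Y$ be the list of its pendant values modulo $1$. We write $t_0$ for its value at the root $0\in U$.

**Lemma 16.** *We have $\mathbb E(Th)_0^2\le\operatorname{mmse}(t_0\mid Y)$.*

*Proof.* Let $\varphi\in\mathbb R^\Lambda$ have density proportional to $e^{-\beta\mathcal E/2}$. By Lemma 15, for every vector $g$,
$$\operatorname{Var}\langle T\varphi,g\rangle=\sup_f\frac{\langle Tf,g\rangle^2}{\beta\mathcal E(f)}\le\sup_\tau\frac{\langle\tau,g\rangle^2}{Q'(\tau)}=\operatorname{Var}\langle t,g\rangle .$$
Thus we can write $t=T\varphi+\zeta$, where $\zeta$ is Gaussian and independent of $\varphi$. Each pendant value of $T\varphi$ is a coordinate of $\varphi$, so the pair $(\varphi\bmod1,\zeta)$ determines $Y$. By Lemma 5,
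$$\mathbb E(Th)_0^2\le\operatorname{mmse}\big((T\varphi)_0\mid\varphi\bmod1\big)=\operatorname{mmse}\big(t_0\mid\varphi\bmod1,\zeta\big)\le\operatorname{mmse}(t_0\mid Y).\qquad\square$$

### 4.2 Recovering the roots modulo one

The increments of $t$ along tree and pendant edges are independent, with variances $1/\kappa$ and $1/\kappa'$. The next lemma is the second moment argument for reconstruction on trees [KS66, EKPS00]. Let $\|\cdot\|$ denote the distance to the nearest integer.

**Lemma 17.** *For every $\varepsilon>0$ there is $\kappa_0$ such that, for all $\kappa\ge\kappa_0$ and $\kappa'>0$, the following holds for some $n=n(\varepsilon,\kappa,\kappa')$. There are functions $(\theta_u)_{u\in U}$ of $Y$ such that the events $\|t_u-\theta_u\|>1/8$ are independent and each has probability at most $\varepsilon$.*

*Proof.* Let $\mu=\exp(-2\pi^2(n/\kappa+1/\kappa'))$ and
$$Z_u=\frac1{2^n\mu}\sum_pe^{2\pi\mathrm i\,t_p},\qquad\theta_u=\frac{\arg Z_u}{2\pi},$$
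where $p$ ranges over the pendants below $u$. Note that $Z_u\neq0$ almost surely. The variables $Z_ue^{-2\pi\mathrm i\,t_u}$ depend on disjoint sets of increments, so they are independent. Each has mean $1$.

The paths from $u$ to two independent uniform pendants share exactly $k<n$ tree edges with probability $2^{-k-1}$, and they coincide with probability $2^{-n}$. With $\alpha=e^{4\pi^2/\kappa}<2$, this gives
$$\mathbb E|Z_u|^2=\sum_{k<n}2^{-k-1}\alpha^k+e^{4\pi^2/\kappa'}(\alpha/2)^n\le\frac1{2-\alpha}+e^{4\pi^2/\kappa'}(\alpha/2)^n .$$
This is at most $1+\varepsilon/4$ if we take first $\kappa_0$ and then $n$ large. By Chebyshev's inequality, $|Z_ue^{-2\pi\mathrm i\,t_u}-1|<1/2$ with probability at least $1-\varepsilon$. In that case $\|t_u-\theta_u\|\le1/12$. $\square$

### 4.3 Proof of Theorem 14

We follow the annealed Peierls argument of [GS20]. Let $t'$ be a conditionally independent copy of $t$ given $Y$. Then $(t',Y)$ has the same law as $(t,Y)$, and
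$$\operatorname{mmse}(t_0\mid Y)=\tfrac12\mathbb E(t_0-t_0')^2 .$$
Set $\theta_u=0$ outside $U$. Call an edge $\{u,v\}$ of $\mathbb Z^2$ *good* if, for both $\tau=t$ and $\tau=t'$,
$$|\tau_u-\tau_v|<1/4,\qquad\|\tau_u-\theta_u\|\le1/8,\qquad\|\tau_v-\theta_v\|\le1/8 .$$
Otherwise call it *bad*. At both ends of a good edge, $t-t'$ is within $1/4$ of an integer, and it changes by less than $1/2$ along the edge. The two integers are therefore equal. Consequently, $|t_v-t'_v|\le1/4$ whenever $v$ is joined to $\mathbb Z^2\setminus U$ by good edges.

**Bad edges are rare.** For a finite set $F$ of lattice edges, any signed sum of the increments of $t$ over $F$ has variance at most $|F|/\kappa$. By a union bound over the signs, all these increments have absolute value at least $1/4$ with probability at most $(2e^{-\kappa/32})^{|F|}$.

Suppose that $k$ given edges are all bad. Then for one of the two fields, either at least $k/4$ of the edges have a large increment, or at least $k/16$ of their endpoints violate the condition involving $\theta$. By Lemma 17, the probability is at most
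$$2\cdot2^k\big(2e^{-\kappa/32}\big)^{k/4}+2\cdot4^k\varepsilon^{k/16}\le10^{-k}.$$
Here we fix a small absolute $\varepsilon$, and then take $\kappa=\beta m/1024$ larger than an absolute constant. This determines $C_*$. The depth $n$ depends on $\beta$, $m$ and $L$, but not on $\Lambda$.

**The error at the origin.** Let $R$ be the least integer $r\ge0$ such that some vertex of $[-r,r]^2$ is joined to $\mathbb Z^2\setminus U$ by a possibly empty path of good edges. If $R>r$, then $[-r,r]^2$ is surrounded by a dual circuit that crosses only bad edges. This circuit has length at least $r$. There are at most $k3^k$ dual circuits of length $k$ around the origin, so $\Pr[R>r]=O(2^{-r})$. Moreover,
$$|t_0-t'_0|\le\tfrac14+H_R,\qquad H_r=\max_{v\in[-r,r]^2}\big(|t_0-t_v|+|t'_0-t'_v|\big).$$
Each difference in this maximum is Gaussian with variance at most $2r/\kappa$, so $\mathbb EH_r^4=O(r^4)$. By Cauchy–Schwarz,
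$$\mathbb EH_R^2\le\sum_r\big(\mathbb EH_r^4\cdot\Pr[R=r]\big)^{1/2}=O(1).$$
By Lemma 16, $\mathbb E(Th)_0^2=O(1)$, uniformly in $\Lambda$.

Finally, fix $x\in V$. The difference $h(x)-(Th)_0$ is an average of differences $h(x)-h(y)$, where $y$ ranges over a finite set that does not depend on $\Lambda$. By Lemma 5, each has second moment at most $d(x,y)/\beta$. Hence $\sup_\Lambda\mathbb E\,h(x)^2<\infty$. $\square$

## A Proof of Theorem 4

The argument is that of [RS17]. For $y\in\mathbb R^N$ and $c\in\{0,1\}^N$, let
$$\rho(y)=\sum_{x\in\mathbb Z^N+y}e^{-Q(x)/2},\qquad F_c(y)=\sum_{x\in2\mathbb Z^N+c+y}e^{-Q(x)/4}.$$
The map $(a,b)\mapsto(a+b,a-b)$ is a bijection from $(\mathbb Z^N+y)\times(\mathbb Z^N+z)$ onto
$$\bigcup_{c\in\{0,1\}^N}(2\mathbb Z^N+c+y+z)\times(2\mathbb Z^N+c+y-z).$$
By the parallelogram law, $\rho(y)\rho(z)=\sum_cF_c(y+z)F_c(y-z)$. Taking $z=0$ gives $\sum_cF_c(y)^2=\rho(y)\rho(0)$. Hence, by Cauchy–Schwarz,
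$$\frac{\rho(y+z)\rho(y-z)}{\rho(y)^2}\ge\frac{\rho(z)^2}{\rho(0)^2}.$$
Since $\rho$ is even, expanding to second order in $z$ gives $\nabla^2\ln\rho(y)\succeq\nabla^2\ln\rho(0)$. Writing $Q(x)=\langle x,Sx\rangle$, we have
$$\nabla^2\ln\rho(y)=S\operatorname{Cov}(X_y)S-S.$$
Since $S$ is invertible, $\operatorname{Cov}(X_y)\succeq\operatorname{Cov}(X_0)$. Finally, $X_0$ has mean zero by symmetry. $\square$
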